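# Transience of favorite points for random walk in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** For simple random walk on the line, for Sinai's walk, and for diffusion in a Brownian environment, the most visited point is known to tend to infinity although the process is recurrent. We prove the same in every stationary environment whose averaged return probabilities satisfy $\sum_n p_n(\log\log n)^3/n<\infty$, in every uniformly elliptic stationary environment on $\mathbb Z^d$ with $d\ge2$, and on every infinite regular graph. On $\mathbb Z$ there is a uniformly elliptic ergodic counterexample. We also obtain the rate of escape for random walks with arbitrary step distribution. On $\mathbb Z$ it is always at least $\sqrt n/(\log n)^{\gamma}$ for every $\gamma>1$, and this range of $\gamma$ is best possible.

## 1. Introduction

Let $G$ be a countable group with identity $o$, and let $\omega$ be a random transition matrix on $G$, called the environment. Given $\omega$, we run the Markov chain
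$$P_x(X_0=x)=1,\qquad P_x(X_{n+1}=z\mid X_n=y)=\omega(y,z).$$
The environment is **stationary** if $(\omega(gy,gz))_{y,z}$ has the same law for all $g\in G$. We do not assume independence, reversibility, irreducibility or bounded jumps. The law of $\omega$ is $\mathbb P$, and the joint law of $\omega$ and the chain started at $o$ is $\mathcal P$. The corresponding expectations are $\mathbb E$ and $\mathcal E$. Put
$$N_n(x)=\#\{0\le k\le n:X_k=x\},\qquad N_n^*=\max_xN_n(x),\qquad \mathfrak F_n=\{x:N_n(x)=N^*_n\}.$$
The elements of $\mathfrak F_n$ are the **favorite points** at time $n$.

Erdős and Révész (1984) asked whether the favorite point of simple random walk on $\mathbb Z$ keeps returning to the origin. Bass and Griffin (1985) showed that it does not. Hu and Shi (2000) reached the same conclusion for Sinai's walk. For the corresponding diffusion, Cheliotis (2008) proved that the favorite point follows the transient process $b$ of valley bottoms. The explanations differ: in a Brownian environment ever deeper valleys draw the favorite point away, while for simple random walk only fluctuations are at work. We ask which environments, and which walks, have a transient favorite point.

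If $N_n^*$ stays bounded, some site remains a favorite forever for a trivial reason. So we say that **the favorite point is transient** if, almost surely on $\{N_n^*\to\infty\}$, each site belongs to $\mathfrak F_n$ for only finitely many $n$. The event $\{N_n^*\to\infty\}$ has probability one whenever every site lies on a closed path of bounded length whose probability is bounded below. This is the case under uniform ellipticity.

**Theorem 1.** *In a stationary environment, the favorite point is transient under either of the following conditions.*

(i) $\displaystyle\sum_{n\ge3}\frac{(\log\log n)^3}{n}\,\mathcal P(X_n=o)<\infty$.

(ii) *$G=\mathbb Z^d$ with $d\ge2$, and $\mathbb E\log\omega(0,u_i)>-\infty$ for the first two coordinate vectors $u_1,u_2$.*

Part (i) resembles Pólya's criterion, but the factor $1/n$ makes a decay like $(\log n)^{-1-\varepsilon}$ sufficient. Part (ii) covers every uniformly elliptic i.i.d. environment in dimension at least two, without having to decide whether the walk is recurrent. The next theorem shows that neither the iterated logarithm in (i) nor the condition $d\ge2$ in (ii) can be dropped.

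**Theorem 2.** *There is a stationary ergodic nearest neighbor environment on $\mathbb Z$, with $\omega(x,x\pm1)\in[1/3,2/3]$ and $\sum_n\mathcal P(X_n=0)/n<\infty$, such that with positive probability $\mathfrak F_n=\{0\}$ for infinitely many $n$.*

For sums of independent steps we get a rate, with no assumption of moments, symmetry or regular variation.

**Theorem 3.** *Let $X$ be a random walk on $\mathbb Z^d$ started at $0$, with $P(X_1=0)<1$ and $P(X_n=0)>0$ for some $n\ge1$.*

(i) *There is a constant $C$ such that, for all $A\subset\mathbb Z^d$ and $n\ge2$,*
$$P\big(\mathfrak F_k\cap A\ne\emptyset\text{ for some }k\in[n,2n]\big)\le C\,\frac{(\log n)^5}{n}\Big(1+\sum_{k\le3n}P(X_k\in A)\Big).$$

(ii) *If $d=1$, then for every $\gamma>1$,*
$$\lim_{n\to\infty}\frac{(\log n)^\gamma}{\sqrt n}\,\min_{x\in\mathfrak F_n}|x|=\infty\quad\text{a.s.}$$

It follows that the favorite point of any such walk stays at the scale of the walk itself, up to a logarithmic change of time. Let $|\cdot|$ be the maximum norm, and let $a(t)$ be the smallest median of $\max_{k\le t}|X_k|$.

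**Corollary.** *For a walk as in Theorem 3, almost surely, for all large $n$ and all $x\in\mathfrak F_n$,*
$$a\big(n/(\log n)^{13}\big)<|x|\le2a\big(n(\log n)^2\big).$$

The last result needs no translation invariance.

**Theorem 4.** *Let $p$ be an irreducible doubly stochastic matrix. Suppose that there are distinct states $x_1,x_2,\dots$ with $\inf_ip(x_i,x_{i+1})>0$. Then the favorite point is transient. In particular, this holds for simple random walk on every infinite connected regular graph, and for every irreducible random walk on an infinite finitely generated group.*

**Remark 1.** For simple random walk, Theorem 3(ii) was proved by Bass and Griffin (1985) for $\gamma>11$ and by Bass (2023) for $\gamma>1$. Lifshits and Shi (2004) showed that it fails for that walk when $\gamma=1$, so our range of $\gamma$ is optimal. For planar simple random walk, Dembo, Peres, Rosen and Zeitouni (2001) showed that the favorite points are at distance $n^{1/2+o(1)}$.

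Transience has also been proved for symmetric stable processes (Bass, Eisenbaum and Shi, 2000) and for certain other symmetric processes (Marcus, 2001; Eisenbaum and Khoshnevisan, 2002). Those extensions use Gaussian isomorphism theorems, which require symmetry. In the other direction, Hu and Shi (2015) found a null recurrent walk on a random tree whose favorite points are tight.

**Remark 2.** We do not claim that the exponents $3$, $5$ and $13$ are optimal. Theorem 1 gives no rate of escape, and we treat only countable state spaces.

The rest of this section sets up notation and outlines the argument. Section 2 proves the theorems, using four auxiliary estimates that are established in Section 3. The constants $c,C$ may change from line to line.

### 1.1. Some definitions

Fix a Markov chain and a state $o$. Let $e_1,e_2,\dots$ be the excursions from $o$ that follow the first visit to $o$. For $y\ne o$, let $\xi_i(y)$ be the number of visits of $e_i$ to $y$, write $\xi=\xi_1$, and put
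$$S_j(y)=\sum_{i=1}^j(\xi_i(y)-1).$$
An event involving $S_j$ always includes the requirement that $j$ excursions are completed. For integers $\sigma,j\ge1$,
$$N_n(o)=j+1>N_n^*-\sigma\quad\Longrightarrow\quad S_j(y)\le\sigma\ \text{ for all }y\ne o.\tag{1}$$
When $\sigma=1$, the inequality on the left says that $o\in\mathfrak F_n$. Given a set $Y$ not containing $o$, let
$$q_j=P_o(S_j<0\text{ on }Y).$$

We call $Y$ **$\kappa$-admissible** if the following hold.

- The state $o$ is recurrent, and $Y$ is contained in its communicating class.
- The invariant measure $\pi$ of that class satisfies $\pi(y)=\pi(o)$ for $y\in Y$.
- Some excursion $e^\circ$ of probability at least $\kappa$ avoids $Y$.

For $y$ in such a set we have $E\xi(y)=1$. Define
$$R_y=R(o,y)=1/P_o(\xi(y)>0).$$
Given that it is positive, $\xi(y)$ is geometric with mean $R_y$, so $E\xi(y)^2=2R_y-1$. Since an excursion is finite, the set $\{y\in Y:R_y\le u\}$ is finite for each $u$. For $s\ge0$ we have $Ee^{-s(\xi(y)-1)}\le e^{s^2R_y}$, and Doob's inequality gives
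$$P_o\Big(\min_{i\le j}S_i(y)\le-\lambda\Big)\le\exp\Big(-\frac{\lambda^2}{4jR_y}\Big),\qquad\lambda>0.\tag{2}$$
Finally, with $\max\emptyset=0$, let
$$\Psi(u)=E_o\big[u\wedge\max\{R_y:y\in Y,\ \xi(y)>0\}\big].$$

### 1.2. Informal description of the proof

As in Bass and Griffin (1985), we measure time by the number of returns to $o$. The first $j$ excursions form a closed loop, and $q_j$ is essentially the probability that the loop starts at its most visited point. In a stationary environment, moving the starting point along a loop does not change its averaged weight. This gives $\sum_j\mathbb Eq_j/j\le C\sum_n\mathcal P(X_n=o)/n$.

Such a bound says that $o$ leads for a small fraction of the indices $j$ in a block $[h,2h)$. It leaves open the possibility that $o$ leads briefly in every block. To exclude this, we turn a brief lead into a lead at a prescribed time by replacing some excursions with the harmless excursion $e^\circ$.

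The cost of the replacement is governed by $\Psi(h)$. If $\Psi(h)$ is small, the replacement hardly changes the law of the unordered family of excursions. If $\Psi(h)$ is large, $o$ has many nearly independent competitors, and a concentration inequality shows that it is unlikely to lead at all.

## 2. Proof of the theorems

Lemma 1 carries out the replacement of excursions. Lemma 2 is the identity for loops, and Lemma 3 estimates its right side for random walks.

### 2.1. A basic lemma

**Lemma 1.** *Let $Y$ be $\kappa$-admissible, let $h,\sigma\ge1$ be integers, and let $\Lambda\ge2$. Assume that*

(a) $\#\{y\in Y:R_y\le h/\Lambda^4\}\le e^\Lambda$;

(b) *either $\sigma=1$, or else $\sigma\le h/(4\Lambda^3)$ and $R_y\ge\sigma^2\Lambda^2/h$ for all $y\in Y$.*

*Then, with $C$ depending only on $\kappa$,*
$$P_o\big(\exists j\in[h,2h):S_j\le\sigma\text{ on }Y\big)\le C\Lambda^3\Big(\sum_{j=h+2\sigma}^{4h}\frac{q_j}{j}+e^{-\Lambda}\Big).$$

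*Proof.* Appending two copies of $e^\circ$ shows that $P_o(S_j\le1\text{ on }Y)\le\kappa^{-2}q_{j+2}$. Hence
$$P_o\big(\exists j\in[h,2h):S_j\le1\text{ on }Y\big)\le3\kappa^{-2}h\sum_{j=h+2}^{4h}\frac{q_j}j.\tag{3}$$
This uses only the existence of $e^\circ$, and it settles the case $\sigma=1$, $h<4\Lambda^3$. In all remaining cases the second alternative in (b) holds.

The lemma is trivial for bounded $\Lambda$, so assume $\Lambda\ge1/\varepsilon$, with $\varepsilon$ from Lemma 4. Then $\sigma\le\varepsilon\sqrt{h(R_y\wedge h)}$ on $Y$, and Lemma 4 bounds our probability by $Ce^{-c\Psi(h)}$. We may therefore also assume that
$$\Psi(h)\le C\Lambda.\tag{4}$$

Set
$$\delta=\lfloor h/\Lambda^3\rfloor,\qquad r=\frac{\delta}{32\Lambda},\qquad\theta_y=1\wedge\sqrt{R_y/r}.$$
Then $\delta\ge4\sigma$ and $h/(64\Lambda^4)\le r\le h/\Lambda^4$. For an excursion $e$, let $t(e)$ be the largest $\theta_y$ among the points $y\in Y$ that it visits. By (4),
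$$Et^2=\Psi(r)/r\le C\Lambda^2/\delta.$$

Fix $j\in[h-\delta,2h)$ and put $M=j+2\delta$. Independently for each $i\in(j,M]$, replace $e_i$ by $e^\circ$ with probability $t(e_i)$. We mark the resulting quantities with a tilde. Note that $\tilde S_i\le S_i$ on $Y$.

*Step 1: a lead is kept until time $M$.* We claim that
$$P_o\big(\exists i\in[j,j+\delta]:S_i\le\sigma\text{ on }Y\big)\le2P(\tilde S_M<0\text{ on }Y).\tag{5}$$
On the event on the left, there is a first $\tau\in[j,j+\delta]$ with $\tilde S_\tau\le\sigma$ on $Y$. Given the modified excursions up to $\tau$, the remaining $M-\tau\ge\delta$ are independent and have the modified law.

If $R_y\ge r$, none of these visits $y$, and so $\tilde S_M(y)\le\sigma-\delta<0$.

If $R_y<r$, take $\lambda=\theta_y/(2R_y)$. The geometric law gives
$$Ee^{\lambda\xi(y)}-1=\frac{1-e^{-\lambda}}{1-R_y(1-e^{-\lambda})}\le\frac{\lambda}{1-\theta_y/2}.$$
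An excursion that visits $y$ is kept with probability at most $1-\theta_y\le(1-\theta_y/2)^2$. So for a modified excursion,
$$Ee^{\lambda(\tilde\xi(y)-1)}\le e^{-\lambda}\big(1+\lambda(1-\theta_y/2)\big)\le e^{-1/(4r)}.$$
By (b), $\lambda\sigma\le\sqrt{h/r}/(2\Lambda)\le4\Lambda$. Thus the conditional probability that $\tilde S_M(y)\ge0$ is at most $e^{\lambda\sigma-\delta/(4r)}\le e^{-4\Lambda}$. By (a) there are at most $e^\Lambda$ such $y$, and (5) follows.

*Step 2: the cost of the modification.* The modified law of an excursion has density
$$f=1-t+\mathbf 1_{\{e^\circ\}}\,Et/P(e^\circ)$$
with respect to the original law. It satisfies $|f-1|\le1/\kappa$ and $E(f-1)^2\le2Et^2/\kappa\le C\Lambda^2/\delta$.

The event $\{S_M<0\text{ on }Y\}$ is symmetric in $e_1,\dots,e_M$. Therefore
$$P(\tilde S_M<0\text{ on }Y)=E[D;\,S_M<0\text{ on }Y],\qquad D=\binom M{2\delta}^{-1}\sum_{|I|=2\delta}\ \prod_{i\in I}f(e_i),$$
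where $I$ ranges over subsets of $\{1,\dots,M\}$. By Maclaurin's inequality,
$$D\le\Big(\frac1M\sum_{i\le M}f(e_i)\Big)^{2\delta}\le\exp\Big(\frac{2\delta}M\sum_{i\le M}(f(e_i)-1)\Big).$$
Since $M\ge h$, we have $2\delta\Lambda/M\le1$. As $f-1$ is bounded and centered,
$$\log ED^\Lambda\le CM\Big(\frac{\delta\Lambda}M\Big)^2\frac{\Lambda^2}\delta\le C\Lambda.$$
Hölder's inequality now gives
$$P(\tilde S_M<0\text{ on }Y)\le Cq_M^{1-1/\Lambda}\le C(q_M+e^{-\Lambda}).$$

*Step 3: averaging.* Insert this bound in (5) and sum over $j\in[h-\delta,2h)$. Each integer of $[h,2h)$ lies in at least $\delta$ of the windows $[j,j+\delta]$, and $M$ stays in $[h+2\sigma,4h]$. Dividing by $\delta\ge h/(2\Lambda^3)$ proves the lemma. ∎

### 2.2. Two lemmata

We combine the random walk loop measure (Lawler and Limic, 2010, Chapter 9) with the mass transport principle (Lyons and Peres, 2016, Chapter 8). The use of cyclic rotations goes back to Spitzer (1956).

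A **loop** is a sequence $\mathbf x=(x_0,\dots,x_t)$ with $t\ge1$ and $x_t=x_0$. Write $|\mathbf x|=t$ and $N(y)=\#\{1\le s\le t:x_s=y\}$, and give the loop the weight
$$\mu(\mathbf x)=\frac1t\prod_{s=1}^t\omega(x_{s-1},x_s).$$
If $F\ge0$ is invariant under cyclic rotation of loops, then averaging over rotations gives
$$\mu\big(F\,N(x)\big)=\sum_{t\ge1}E_x[F(X_0,\dots,X_t);X_t=x].\tag{6}$$
Suppose that the environment is stationary, and that $f(\omega,x,y)\ge0$ is invariant under simultaneous translation of its arguments. Then $\mathbb Ef(\omega,o,y)=\mathbb Ef(\omega,y^{-1},o)$, so
$$\mathbb E\sum_yf(\omega,o,y)=\mathbb E\sum_xf(\omega,x,o).\tag{7}$$

Let $\mathcal M\subset G$, and sets $Y_x\not\ni x$ for $x\in\mathcal M$, be defined from $\omega$ by a rule that commutes with translations. Say that $x$ **wins** a loop if $x\in\mathcal M$, $N(x)>0$, and $N(x)>N(y)$ for all $y\in Y_x$. Define $q_j$ using $Y=Y_o$, with $q_j=0$ if $o\notin\mathcal M$.

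**Lemma 2.** *Suppose that the environment is stationary and that each loop has at most $m$ winners. Then for every nondecreasing $\phi\ge0$,*
$$\sum_{j\ge1}\frac{\phi(j)}j\,\mathbb Eq_j\le m\sum_{t\ge1}\frac1t\,\mathcal E[\phi(N_t^*);X_t=o].$$
*Also, for each integer $h\ge1$, the variable $Z_h=\mu\big(\mathbf 1_{\{o\text{ wins}\}}\,\#\{y:h/2\le N(y)\le4h\}\big)$ satisfies $\mathbb EZ_h\le4m$.*

*Proof.* By (6), $\mu(o\text{ wins},\,N(o)=j)=q_j/j$ and $\mu(N(o)=j)\le1/j$. Apply (7) to
$$f(\omega,x,y)=\mu\big(\mathbf 1_{\{x\text{ wins}\}}\,\phi(N(x))\,N(y)/|\mathbf x|\big).$$
The left side of (7) is $\sum_j\phi(j)\mathbb Eq_j/j$. The right side is at most $m\,\mathbb E\mu\big(\phi(\max_yN(y))\,N(o)/|\mathbf x|\big)$, and (6) gives the first claim.

For the second, take $f(\omega,x,y)=\mu(x\text{ wins},\ h/2\le N(y)\le4h)$. This gives $\mathbb EZ_h\le m\sum_{h/2\le j\le4h}1/j\le4m$. ∎

Now let $X$ be a walk as in Theorem 3, and put $g_n=\sum_{k=0}^nP(X_k=0)$. This sequence is subadditive. Lemma 5, applied to one coordinate, gives $g_n\le C\sqrt n$. For integers $k,b\ge1$, the strong Markov property gives
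$$P(N_t(x)\ge kb)\le P(N_t(0)\ge b)^k,\qquad\text{and hence}\qquad P(N_{2n}(x)\ge u)\le2e^{-cu/g_n}.\tag{8}$$

**Lemma 3.** *For large $n$ and $2\le\Lambda\le\sqrt n/2$, there is an integer $J\ge2\vee(cg_n/\Lambda)$ such that $P(N_n^*<J)\le2e^{-\Lambda}$ and*
$$\sum_{t\ge1}\frac1tP(X_t=0,\ N_t^*>J)\le C\min\Big\{\frac{\Lambda g_n\log n}{n},\ \sqrt{\frac\Lambda n}\Big\}.$$

*Proof.* Let $n'=\lfloor n/(2\Lambda)\rfloor$, and let $J$ be the largest integer with $P(N^*_{n'}\ge J)\ge1/2$. Since $N_t^*\to\infty$, we have $J\ge2$ for large $n$. By (8) with $b=J+1$, we have $g_{n'}\le2(J+1)$, so $J\ge cg_n/\Lambda$ by subadditivity.

Increments over consecutive time blocks are independent. Hence $P(N^*_n<J)\le2^{-\lfloor n/n'\rfloor}\le2e^{-\Lambda}$. For the same reason, $P(N_s^*\le J)^{\lfloor n'/s\rfloor}>1/2$, which gives $P(N_s^*>J)\le2s/n'$ for all $s\ge1$.

The strong Markov property at the first time that $N^*$ exceeds $J$ now yields
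$$\sum_{s\le t<2s}\frac1tP(X_t=0,\ N_t^*>J)\le\frac{g_{2s}}sP(N^*_{2s}>J)\le\frac{Cg_{2s}}{s\vee n'}.$$
We sum over $s=1,2,4,\dots$. Using $g_{2s}\le C\sqrt s$, the sum is at most $C/\sqrt{n'}$, and the terms with $s>n^2$ contribute at most $C/n$. Each of the other $O(\log n)$ terms is at most $Cg_n/n'$ by subadditivity. This gives both bounds. ∎

### 2.3. Proof of the main results

#### 2.3.1. Proof of Theorem 1

Fix $\kappa>0$. Let $\mathcal M$ be the set of recurrent states $x$ with two properties: the invariant measure of the class of $x$ attains its maximum at $x$, and some excursion from $x$ has probability at least $\kappa$ and length at most $1/\kappa$.

For $x\in\mathcal M$, choose such an excursion using a fixed enumeration of the loops at $o$, translated to $x$. Let $K_x$ be its set of sites, and put $Y_x=\mathcal M\setminus K_x$. If $x$ is a winner of a loop with the fewest visits among the winners, then every winner lies in $K_x$. So Lemma 2 applies with $m=1/\kappa$.

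Suppose that $N_n^*\to\infty$ and that $x$ is a favorite infinitely often. Then $x$ is visited infinitely often, so almost surely it is recurrent. On its class, $N_n(y)/N_n(x)\to\pi(y)/\pi(x)$, so $\pi$ is maximal at $x$. Thus $x\in\mathcal M$ for some rational $\kappa$. By (1), stationarity and the Borel–Cantelli lemma, it is enough to show that almost surely on $\{o\in\mathcal M\}$,
$$\sum_kP_o(A_k)<\infty,\qquad A_k=\{\exists j\in[2^k,2^{k+1}):S_j\le1\text{ on }Y_o\}.$$
Points outside the class of $o$ affect neither $A_k$ nor $q_j$. Removing them from $Y_o$ leaves a $\kappa$-admissible set $Y$.

Let $k\ge3$, $h=2^k$ and $\Lambda_0=\lceil\frac54\log k\rceil$. Let $\Lambda=\Lambda(k,\omega)$ be the smallest integer $\Lambda\ge\Lambda_0$ for which condition (a) of Lemma 1 holds.

Suppose that $\Lambda>\Lambda_0$. Then $U=\{y\in Y:R_y\le h/(\Lambda-1)^4\}$ has more than $e^{\Lambda-1}$ points. For $y\in U$ and $j\in[h,4h]$, (2) gives
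$$P_o(S_j(y)\le-j/2)\le e^{-(\Lambda-1)^4/16}\le Ce^{-\Lambda}.$$
By Markov's inequality, outside an event of probability $Ce^{-\Lambda}$, at least half of the points of $U$ receive $h/2$ or more visits during the first $j$ excursions. If $S_j<0$ on $Y$, they also receive fewer than $4h$. By (6), it follows that
$$\sum_{j=h}^{4h}\frac{q_j}j\le Ce^{-\Lambda}(1+Z_h).$$

For every $\Lambda\ge\Lambda_0$ we have $\Lambda^3e^{-\Lambda}\le Ck^{-6/5}$. So in all cases Lemma 1 gives
$$P_o(A_k)\le C\,\mathbf 1_{\{\Lambda=\Lambda_0\}}(\log k)^3\sum_{j=h}^{4h}\frac{q_j}j+Ck^{-6/5}(1+Z_h).\tag{9}$$
The last term is almost surely summable in $k$, because $\mathbb EZ_h\le4/\kappa$.

Under (i), the first term has summable expectation, by Lemma 2 with $\phi(j)=(\log\log(j+16))^3$. This proves the theorem in that case.

Under (ii), we show that $\Lambda>\Lambda_0$ for all large $k$. Let $Q_\ell=\{s_1u_1+s_2u_2:0\le s_1,s_2<\ell\}$. By the ergodic theorem, $|\mathcal M\cap Q_\ell|/\ell^2$ converges almost surely, and the limit is positive on $\{0\in\mathcal M\}$.

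For $y\in Q_\ell$, let $e^{-T(y)}$ be the probability of the path from $0$ to $y$ that takes its steps $u_1$ first and its steps $u_2$ afterwards. Then $\mathbb ET(y)\le C\ell$. So the expected proportion of $y\in Q_\ell$ with $T(y)>\ell^{5/4}$ is at most $C\ell^{-1/4}$. Along powers of two, this proportion tends to zero almost surely.

When $0\in\mathcal M$, each $y\in Q_\ell\cap Y_0$ is in the class of $0$ and has $R_y\le e^{T(y)}$. Take for $\ell$ a power of two of order $k^{2/3}$. We find that, for large $k$, at least $c(\omega)k^{4/3}$ points $y\in Y$ satisfy
$$R_y\le\exp(Ck^{5/6})\le2^k/\Lambda_0^4.$$
Their number exceeds $e^{\Lambda_0}$. Hence $\Lambda>\Lambda_0$, and the first term in (9) vanishes for all large $k$. ∎

#### 2.3.2. Proof of Theorem 2

We will choose rapidly increasing primes $\ell_i$. Put $H_0=0$ and $H_i=\lfloor2^{-i-4}\ell_i\rfloor$. Let $U_i$ be independent and uniform modulo $\ell_i$, and define
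$$V_i(x)=\big(H_i-\operatorname{dist}(x,U_i+\ell_i\mathbb Z)\big)^+,\qquad V=\sup_iV_i.$$
Since $\mathbb P(V_i(x)>0)\le2^{-i-3}$, the function $V$ is almost surely finite, and $|V(x+1)-V(x)|\le1$. Give the edge $\{x,x+1\}$ the conductance $c_x=2^{-V(x)}$, so that
$$\omega(x,x+1)=1-\omega(x,x-1)=\frac{c_x}{c_{x-1}+c_x}\in[1/3,2/3].\tag{10}$$
This environment is stationary and ergodic, as a factor of the ergodic rotation on $\prod_i\mathbb Z/\ell_i\mathbb Z$.

Choose the $\ell_i$ inductively so that $H_i$ increases, $H_i\ge2^{-i-5}\ell_i$, $\sum_i\ell_{i-1}/\ell_i<\infty$, and $\ell_i$ exceeds the number $\ell_*$ of Lemma 7 for $v=H_{i-1}$ and $\varepsilon=2^{-i-5}$.

By the Borel–Cantelli lemma, almost surely for all large $i$, every $V_{i'}$ with $i'>i$ vanishes on $[-\ell_i,\ell_i]$. With probability at least $3/4$ we also have $V(-1)=V(0)=0$. Fix such an environment.

Let $I_i$ be the interval between the two consecutive points of $U_i+\ell_i\mathbb Z$ that surround $0$. On $I_i$, the function $V_i$ is nondecreasing away from $0$, and $V_i\le V\le V_i+H_{i-1}$ for large $i$. Lemma 7 shows that, with probability at least $1-2^{-i-5}$, we have $\mathfrak F_n=\{0\}$ for some $n\ge\ell_i$. So almost surely this happens for infinitely many $n$.

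Finally, apply (7) to $f(\omega,x,y)=\mu(\mathbf 1_{\{\min\mathbf x=x\}}N(y)/|\mathbf x|)$. Together with (6), this gives
$$\sum_{n\ge1}\frac{\mathcal P(X_n=0)}n=\mathbb E\,\mu(\min\mathbf x=0)\le\sum_{j\ge1}\frac{(2/3)^j}j<\infty.\qquad∎$$

#### 2.3.3. Proof of Theorem 3

We may take $n$ large throughout.

If the walk is recurrent, the class of $0$ is a subgroup on which $\pi$ is constant. The number $R(x,y)$ is the mean number of visits to $x$, starting from $x$, before $y$ is hit. The mean occupation measure of a round trip from $x$ to $y$ and back is invariant, so it equals $R(x,y)$ at every site of the class. It follows that $R$, with $R(x,x)=0$, is a translation invariant metric.

Let $B(u)=\{y:R(0,y)\le u\}$ and $v(u)=|B(u)|$. Splitting the visits to $0$ at the hitting time of $y$ gives $g_n\le R(0,y)+\sum_{k\le n}P(X_k=-y)$. Summing over $y\in B(g_n/2)$, we get
$$v(g_n/2)\le2(n+1)/g_n.\tag{11}$$

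**Part (i).** Let $K$ be the set of sites of a fixed excursion from $0$ that has positive probability. Use $\mathcal M=\mathbb Z^d$ and $Y_x=\mathbb Z^d\setminus(x+K)$. As before, a loop has at most $|K|$ winners.

Take $\Lambda=2\log n$, take $J$ from Lemma 3, and let $H=Cg_n\log n$ with $C$ large. Applying (8) to the walk restarted at each time $k\le2n$, we see that
$$J\le N^*_n\le N_{2n}^*\le H$$
outside an event of probability $C/n$.

Cover $[J-1,H]$ by the blocks $[h,2h)$ with $h=2^i(J-1)\le H$. If the walk is recurrent, Lemma 1 with $\sigma=1$ applies to each block, after $Y_0$ is restricted to the class of $0$. Condition (a) follows from (11). If the walk is transient, then $h\le C\log n$ and we use (3) instead. In both cases, Lemma 2 with $\phi=\mathbf 1_{(J,\infty)}$ and Lemma 3 give
$$P_0\big(\exists j\in[J-1,H]:S_j\le1\text{ on }Y_0\big)\le C(\log n)^3\Big(\sum_{j>J}\frac{q_j}j+\frac{\log n}{n^2}\Big)\le C\,\frac{g_n(\log n)^5}n.$$
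By (1) and the strong Markov property at the first visit to $x$, the probability in (i) is at most
$$\frac Cn+C\,\frac{(\log n)^5}n\sum_{x\in A}g_nP(N_{2n}(x)>0).$$
Since $g_nP(N_{2n}(x)>0)\le\sum_{k\le3n}P(X_k=x)$, part (i) follows.

**Part (ii).** Fix $\gamma\in(1,2)$ and put $a=\sqrt n/(\log n)^\gamma$ and $g=g_n$. Let $E_n$ be the event that $\mathfrak F_k$ meets $[-a,a]$ for some $k\in[n,2n]$. We will show that
$$P(E_n)\le(\log n)^{-\gamma+o(1)}.\tag{12}$$
This is summable along powers of two. Since $\gamma$ can be taken arbitrarily close to $1$, it proves (ii).

If $g\le\sqrt n/(\log n)^5$, then (12) follows from (i), because $\sum_{k\le3n}P(|X_k|\le a)\le Cag$. So suppose that $g>\sqrt n/(\log n)^5$. For large $n$, this can happen only if the walk is recurrent. After dividing by an integer, we may assume that it is irreducible on $\mathbb Z$. Then $R(0,y)\le R(0,1)|y|$, and so $v(u)\ge cu$.

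The plan is to apply Lemma 1 with competitors on a sparse lattice, which allows us to take
$$\Lambda=100\log\log n.$$

*Choice of a scale.* Put $L=(\log n)^{11}$. By (11), $v(g/L)/v(g/L^2)\le CL^3$. The interval $[g/L^2,g/L]$ contains $\lfloor\log L/(7\log\Lambda)\rfloor$ consecutive intervals of the form $[r,\Lambda^7r]$. One of them therefore satisfies
$$v(\Lambda^7r)\le\Lambda^Cv(r).\tag{13}$$

For this $r$ we have $B(r)\subset[-a,a]$. Indeed, suppose that $z\in B(r)$ and $|z|>a$. Let $b=a\wedge\big(g/(4R(0,1))\big)$. The integer intervals $iz+[0,b]$, $0\le i\le L/4$, are disjoint and lie in $B(g/2)$. By (11), $Lb\le Cn/g$. This implies $L\le C(\log n)^{10}$, which is false for large $n$.

Let $\ell$ be the largest power of two with $R(0,1)\ell\le r$. Then
$$\ell\le a\le L^3\ell,\qquad v(r)\ge\ell,\qquad|B(u)\cap\ell\mathbb Z|\le v(u+r)/\ell.\tag{14}$$

*A favorite has many near favorites around it.* Take $J$ from Lemma 3, and put
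$$H=\lceil C_1\Lambda g\rceil,\qquad\sigma=\lceil C_0\sqrt{Hr\Lambda}\,\rceil\le C\Lambda\sqrt{gr}.$$
Here $C_0$ is the constant in Lemma 6 and $C_1$ is large. By Lemma 3, Lemma 6 and (8), the following hold outside an event of probability $Ce^{-\Lambda}$.

- $N_n^*\ge J$.
- $N_{2n}(y)\le H/2$ for all $y\in\ell\mathbb Z\cap[-2a,2a]$.
- $|N_t(x)\wedge H-N_t(z)\wedge H|<\sigma$ for all $t$ and all $x,z\in[-2a,2a]$ with $R(x,z)\le r$.

Assume these, and let $x\in\mathfrak F_k\cap[-a,a]$ with $k\in[n,2n]$. Comparing $x$ with the nearest point of $\ell\mathbb Z$ shows that $N_k^*<H$. Consequently each of the $v(r)$ points $z\in x+B(r)$ has $N_k(z)>N_k^*-\sigma$. These points all lie in $[-2a,2a]$. By (1) and Markov's inequality,
$$P(E_n)\le Ce^{-\Lambda}+\frac{4a+1}{v(r)}\,P_0\big(\exists j\in[J-\sigma,H]:S_j\le\sigma\text{ on }Y\big),\tag{15}$$
where we choose $Y=\ell\mathbb Z\setminus B(\Lambda^6r)$. For large $n$, this set is $\kappa$-admissible with a fixed $\kappa$.

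*Application of the lemmata.* Cover $[J-\sigma,H]$ by the blocks $[h,2h)$ with $h=2^i(J-\sigma)\le H$. They satisfy $cg/\Lambda\le h\le H$, and there are at most $\Lambda$ of them.

Condition (a) of Lemma 1 holds because, by (11) and (14), the set to be counted has at most $v(g/2)/\ell\le CL^3\le e^\Lambda$ points. Condition (b) holds because
$$\sigma\le C\Lambda g/\sqrt L\le h/(4\Lambda^3)\qquad\text{and}\qquad\sigma^2\Lambda^2/h\le C\Lambda^5r\le\Lambda^6r.$$

With $Y_x=x+Y$, a loop has at most $|B(\Lambda^6r)\cap\ell\mathbb Z|$ winners in each residue class modulo $\ell$. By (14) it has at most $v(\Lambda^7r)$ winners in all. Lemmata 1, 2 and 3 therefore bound the last probability in (15) by
$$C\Lambda^3\Big(\sum_{j>J}\frac{q_j}j+\Lambda e^{-\Lambda}\Big)\le C\Lambda^4\Big(\frac{v(\Lambda^7r)}{\sqrt n}+e^{-\Lambda}\Big).$$
By (13) and (14), $P(E_n)\le\Lambda^C(a/\sqrt n+L^3e^{-\Lambda})$. This is (12). ∎

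#### 2.3.4. Proof of the Corollary

Let $n$ be a large power of two and $t=2n/(\log n)^{13}$. Then $a(t)>0$, and $\max_{k\le t}|X_k|\ge a(t)$ with probability at least $1/2$. By Etemadi's maximal inequality, there are $s\le t$ and a coordinate of $X_s$ whose absolute value is at least $a(t)/3$ with probability at least $1/(6d)$.

Apply Lemma 5, with $r=a(t)/4$, to this coordinate along each residue class of times modulo $s$. We get
$$\sum_{k\le3n}P(|X_k|\le a(t))\le Cs\sqrt{n/s}\le C\sqrt{nt}.$$
By Theorem 3(i), the probability that some favorite point during $[n,2n]$ has norm at most $a(t)$ is $O((\log n)^{-3/2})$. This is summable along powers of two, which gives the lower bound.

For the upper bound, let $T=n(\log n)^2$. By independence of increments,
$$\tfrac12\le P\Big(\max_{k\le T}|X_k|\le a(T)\Big)\le P\Big(\max_{k\le2n}|X_k|\le2a(T)\Big)^{\lfloor T/(2n)\rfloor}.$$
So $P(\max_{k\le2n}|X_k|>2a(T))\le C(\log n)^{-2}$, which is also summable. ∎

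#### 2.3.5. Proof of Theorem 4

If the chain is transient, each site is visited finitely often and there is nothing to prove. Otherwise $\pi$ is constant. Fix a state $o$ and an excursion from $o$ of positive probability, and let $Y$ be the set of sites off that excursion. After discarding finitely many terms, all $x_i$ lie in $Y$.

Let $\eta=\inf_ip(x_i,x_{i+1})$. Then $R_{x_{i+1}}\le R_{x_i}/\eta$, and $R_{x_i}\to\infty$. So for every $s\ge R_{x_1}$ there is an $i$ with $s<R_{x_i}\le s/\eta$. An excursion visits this $x_i$ with probability at least $\eta/s$. Integrating over $s\le h$ gives
$$\Psi(h)\ge\eta\log(h/R_{x_1}).$$
By Lemma 4, $P_o(\exists j\in[h,2h):S_j\le1\text{ on }Y)\le Ch^{-c}$ for large $h$. The Borel–Cantelli lemma and (1) prove transience.

In the two examples, the sequence $(x_i)$ exists by König's lemma. For a group, apply it to a finite set of steps that generates the group as a semigroup. ∎

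## 3. Some lemmata

We use the convex distance inequality of Talagrand (1995, Theorem 4.1.1) in the following form.

**Fact 1.** Let $e=(e_1,\dots,e_m)$ have independent coordinates in a countable set, and let $P(e\in B)>0$. There is a function $d\ge0$ with $E\exp(d(e)^2/4)\le1/P(e\in B)$ such that, for all $e$ and all $\alpha\in[0,\infty)^m$,
$$\min_{e'\in B}\sum_{i:e_i\ne e_i'}\alpha_i\le d(e)\Big(\sum_i\alpha_i^2\Big)^{1/2}.$$

**Lemma 4.** *There are $\varepsilon,c,C>0$, depending only on $\kappa$, such that for every $\kappa$-admissible $Y$ and every integer $h\ge1$,*
$$P_o\Big(\exists j\in[h,2h):S_j(y)\le\varepsilon\sqrt{h(R_y\wedge h)}\text{ for all }y\in Y\Big)\le Ce^{-c\Psi(h)}.$$

*Proof.* Put $w(y)=\sqrt{R_y\wedge h}$ on $Y$, and $w=0$ elsewhere.

*A single competitor.* For $y\in Y$ we have $P(|\xi(y)-1|\ge R_y/2)\ge c/R_y$. If $R_y\le2$, this follows from $P(\xi(y)=0)\ge\kappa$. If $R_y>2$, it follows from the geometric tail.

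By Hölder's inequality, a binomial variable $Q$ with mean $b$ has $E\sqrt Q\ge b/\sqrt{1+b}$. So for $j\ge h$, the Marcinkiewicz–Zygmund inequality gives
$$ES_j(y)^+=\tfrac12E|S_j(y)|\ge cE\Big(\sum_{i\le j}(\xi_i(y)-1)^2\Big)^{1/2}\ge\frac{cj}{\sqrt{1+j/R_y}}\ge3\varepsilon\sqrt h\,w(y)$$
for some $\varepsilon=\varepsilon(\kappa)\in(0,1)$.

Let $\beta=\varepsilon^2/9$. Fix $j\in[h,2h)$, and let $I$ be the set of integers in $[j,j+\beta h]$. By Doob's inequality, and because the steps of $S(y)$ are at least $-1$,
$$E\max_{i\in I}\big(S_j(y)-S_i(y)\big)\le\min\{2\sqrt{2\beta hR_y},\ \beta h\}\le\varepsilon\sqrt h\,w(y).$$
Therefore
$$\Delta(y):=\Big(\min_{i\in I}S_i(y)-\varepsilon\sqrt h\,w(y)\Big)^+\quad\text{satisfies}\quad E\Delta(y)\ge\varepsilon\sqrt h\,w(y).\tag{16}$$
A bounded number of such sets $I$ cover $[h,2h)$. So it is enough to bound the probability of
$$B=\{\exists i\in I:S_i\le\varepsilon\sqrt h\,w\text{ on }Y\}.$$
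This event depends only on $e_1,\dots,e_{3h}$, and we may assume that $P(B)>0$.

*Weights on the competitors.* Consider one excursion $X_0,\dots,X_\tau$. For $1\le t\le\tau$, let $M_t=\max_{t\le s\le\tau}w(X_s)$. Then $M_\tau=0$ and $EM_1^2=\Psi(h)$. For $t<\tau$,
$$M_t-M_{t+1}=(w(X_t)-M_{t+1})^+.$$
By the Markov property, the conditional mean of this difference given $X_0,\dots,X_t$ is $\rho(X_t)$, for a function $\rho\ge0$ that vanishes off $Y$. Put
$$\zeta=\sum_{0<t<\tau}\rho(X_t)=\sum_y\rho(y)\xi(y).$$
Recall that $E\xi(y)=1$, and note that $w(X_t)=M_t$ whenever $M_t>M_{t+1}$. Hence
$$\sum_y\rho(y)w(y)=E\sum_{0<t<\tau}M_t(M_t-M_{t+1})\ge\tfrac12\Psi(h).\tag{17}$$
Also $E\zeta=EM_1<\infty$. The usual computation for the square of a compensator gives
$$E\zeta^2\le2E\sum_{0<t<\tau}\rho(X_t)\sum_{t\le s<\tau}\rho(X_s)=2E\sum_{0<t<\tau}\rho(X_t)M_t\le2E\zeta M_1.$$
The right side is finite because $M_1\le\sqrt h$. By the Cauchy–Schwarz inequality, $E\zeta^2\le4\Psi(h)$.

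*Concentration.* For any $e'\in B$ and any $y\in Y$, we have $\Delta(y)\le\sum_{i:e_i\ne e'_i}\xi_i(y)$. Multiply by $\rho(y)$, sum over $y$, and apply Fact 1 with $\alpha_i=\zeta(e_i)$. This gives
$$\sum_y\rho(y)\Delta(y)\le d(e)\Big(\sum_{i\le3h}\zeta(e_i)^2\Big)^{1/2}.$$
By Jensen's inequality, $Ed^2\le4\log(1/P(B))$. Taking expectations and using (16) and (17), we obtain
$$\tfrac12\varepsilon\sqrt h\,\Psi(h)\le\Big(4\log\frac1{P(B)}\Big)^{1/2}\big(12h\Psi(h)\big)^{1/2}.$$
Thus $P(B)\le\exp(-\varepsilon^2\Psi(h)/192)$. ∎

**Lemma 5.** *Let $Z$ be a real random walk started at $0$, with $P(|Z_1|>r)\ge\varepsilon$, where $r,\varepsilon>0$. Then for all $x\in\mathbb R$ and $n\ge1$,*
$$\sum_{k\le n}P(Z_k\in[x,x+r])\le C\sqrt{n/\varepsilon},$$
*where $C$ is an absolute constant.*

*Proof.* Let $Z'$ be the walk that takes the next step of $Z$ with probability $1/2$ and otherwise stays put. An interval of length $r$ misses either $0$ or the set $\{z:|z|>r\}$. So it contains $Z_1'$ with probability at most $1-\varepsilon/2$. The Kolmogorov–Rogozin inequality (Petrov, 1995, Chapter 2) then gives $P(Z_k'\in[x,x+r])\le C/\sqrt{k\varepsilon}$.

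With probability at least $1/2$, independently of $Z$, the walk $Z'$ uses at least $n$ steps of $Z$ by time $2n$. So the sum in the lemma is at most $2\sum_{k\le2n}P(Z_k'\in[x,x+r])$. ∎

**Lemma 6.** *Let $X$ be an irreducible recurrent random walk on $\mathbb Z$. Let $H\ge1$ be an integer, $\Lambda\ge1$, and $\ell$ a power of two. Suppose that $r\ge R(0,1)\ell$ and $\ell\le a\le e^\Lambda\ell$. Then, with probability at least $1-Ce^{-\Lambda}$,*
$$|N_t(x)\wedge H-N_t(z)\wedge H|<C_0\sqrt{Hr\Lambda}$$
*for all $t$ and all $x,z\in[-2a,2a]$ with $R(x,z)\le r$. The constants $C,C_0$ are absolute.*

*Proof.* Let $y\ne y'$ satisfy $R(y,y')\le u$. Apply (2) to the first $H$ excursions from $y$. With probability at least $1-e^{-\lambda^2/(4Hu)}$,
$$N_t(y')\wedge H\ge N_t(y)\wedge H-1-\lambda\quad\text{for all }t.$$
For $0\le i\le\log_2\ell$, we use this with $u=3\cdot2^{-i}r$ and $\lambda=\lambda_i=\sqrt{12Hu(\Lambda+i)}$, for all ordered pairs of neighbors in $2^{-i}\ell\mathbb Z\cap[-3a,3a]$. For $i=0$, we also use it for all pairs in $\ell\mathbb Z\cap[-3a,3a]$ at $R$-distance at most $3r$. The total probability of failure is at most
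$$C\sum_i2^ie^{2\Lambda}e^{-3(\Lambda+i)}\le Ce^{-\Lambda}.$$

Now round $x$ and $z$ down successively to multiples of $2,4,\dots,\ell$. The two resulting points are at $R$-distance at most $3r$. Along this chain, the truncated local time changes by at most $3\sum_i(1+\lambda_i)<C_0\sqrt{Hr\Lambda}$. ∎

The last lemma uses two facts about the standard Gaussian measure $\Phi$ on $\mathbb R^m$.

**Fact 2** (Bentkus, 2003). If $D^{(1)},D^{(2)},\dots$ are i.i.d. and centered, with identity covariance, then for every convex set $K$,
$$\Big|P\Big(j^{-1/2}\sum_{i\le j}D^{(i)}\in K\Big)-\Phi(K)\Big|\le\frac{Cm^{1/4}E\|D^{(1)}\|_2^3}{\sqrt j}.$$

**Fact 3.** If $\Gamma,\Gamma'$ are jointly Gaussian standard vectors with cross-covariance $\rho\,\mathrm{Id}$, where $0<\rho\le\rho_0<1$, then
$$\operatorname{Cov}\big(\mathbf 1_K(\Gamma),\mathbf 1_K(\Gamma')\big)\le(\rho/\rho_0)\,\Phi(K)^{2/(1+\rho_0)}.$$

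For $\rho=\rho_0$, this follows from hypercontractivity (Nelson, 1973). The general case follows because, by the Hermite expansion, the covariance is a power series in $\rho$ with nonnegative coefficients and no constant term.

**Lemma 7.** *For all $v\ge0$ and $\varepsilon>0$ there is an $\ell_*$ with the following property. Let $V:\mathbb Z\to\{0,1,\dots\}$ be $1$-Lipschitz with $V(-1)=V(0)=0$. Let $I=[x^-,x^+]$ be an interval of length $\ell\ge\ell_*$ that contains $0$. Suppose that $V(x^\pm)\ge\varepsilon\ell$, and that $V(x)\le V(y)+v$ whenever $y\in I$ and $x$ lies between $0$ and $y$. Then the walk (10) satisfies*
$$P_0(\mathfrak F_n=\{0\}\text{ for some }n\ge\ell)\ge1-\varepsilon.$$

*Proof.* Constants may depend on $v$ and $\varepsilon$. Since $c_x\le1$, the walk is recurrent, with invariant measure $\pi(x)=c_{x-1}+c_x$.

Fix a small $\beta>0$. We consider the indices $j_s=\lceil e^{\beta s}\rceil$ for the integers $s$ with $\varepsilon\ell/4\le\beta s\le\varepsilon\ell/2$. Their number $T$ is asymptotic to $\varepsilon\ell/(4\beta)$ as $\ell\to\infty$. It is enough to find an $s$ with $S_{j_s}<0$ on $\mathbb Z\setminus\{0\}$.

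*Sites that do not compete.* The mean number of steps from $x$ to $x+1$ in one excursion is $c_x/2$. So the probability that one of the first $\max_sj_s$ excursions leaves $(x^-,x^+]$ is at most $Ce^{\varepsilon\ell/2}2^{-\varepsilon\ell}=o(1)$.

Let $Y$ be the set of nonzero $y\in(x^-,x^+]$ with $V(y-1)=V(y)=0$. Any other nonzero $y$ in this interval has $E\xi(y)\le3/4$. Given that it is positive, $\xi(y)$ is geometric. Its mean is then $\pi(y)$ times the resistance between $0$ and $y$, which is at most $C\ell$. By Chebyshev's inequality, $P(S_j(y)\ge0)\le C\ell/j$. Thus, with probability $1-o(1)$, we have $S_{j_s}(y)<0$ for all $s$ and all $y\notin Y\cup\{0\}$.

*The sites in $Y$.* Let $[y^-,y^+]$ be the smallest interval containing the zeros of $V$ in $I$. On it, $V\le v$. Let $Z_x$ be $2/c_x$ times the number of steps from $x$ to $x+1$ in one excursion. Then $Z_{-1}+Z_0=2$, and $\xi(y)=(Z_{y-1}+Z_y)/2$ for $y\in Y$.

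On each side of $0$, the numbers of crossings of successive edges form a branching process with geometric offspring. Hence the variables
$$Z_0-1,\qquad Z_x-Z_{x-1}\ \ (1\le x\le y^+),\qquad Z_{x-1}-Z_x\ \ (y^-<x\le-1)$$
are centered and uncorrelated. The first has variance $1$, and the others have variance $2/c_{x-1}+2/c_x\in[4,2^{v+2}]$.

After normalization, they form a vector $D\in\mathbb R^m$ with $m\le\ell$ and identity covariance. The geometric tails give $E\|D\|_2^3\le C\ell^5$. The event $\{S_j<0\text{ on }Y\}$ says that the sum of $j$ independent copies of $D$ lies in a certain convex cone $K$.

We claim that $q:=\Phi(K)\ge c/\ell$. Let $\eta_x$ be the Gaussian counterpart of $Z_x-1$, so that $\eta_{-1}=-\eta_0$. Membership in $K$ is implied by the three independent events
$$|\eta_0|<1,\qquad\eta_x\le\eta_0-2\ \ (1\le x\le y^+),\qquad\eta_x\le\eta_{-1}-2\ \ (y^-\le x\le-2).$$
Each of the last two has probability at least $c/\sqrt\ell$. To see this, require the first increment to be at most $-3$, and embed the later increments in a Brownian motion that stays below $1$ for time $2^{v+2}\ell$. This proves the claim.

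*Second moment.* Let $B_s=\{S_{j_s}<0\text{ on }Y\}$. By Fact 2, the probabilities $P(B_s)$ and $P(B_s\cap B_{s'})$ differ from their Gaussian counterparts by an amount exponentially small in $\ell$. For the intersection, with $s<s'$, apply Fact 2 first to the excursions between $j_s$ and $j_{s'}$, given the earlier ones. Then apply it to the earlier ones, using the convexity of $K\cap(K-z)$.

Put $\rho_0=e^{-\beta/3}$ and $\alpha=(1-\rho_0)/(1+\rho_0)$. For large $\ell$, the correlation $\sqrt{j_s/j_{s'}}$ is at most $\rho_0^{s'-s}$. Fact 3 and Chebyshev's inequality give
$$P(\text{no }B_s\text{ occurs})\le\frac{1+C_\beta q^\alpha}{Tq}+o(1)\le C\beta+C_\beta\ell^{-\alpha}+o(1).$$
Choose $\beta$ with $C\beta<\varepsilon/2$, and then choose $\ell_*$ large. ∎

## References

Bass, R. F. (2023). The rate of escape of the most visited site of Brownian motion. *Electron. J. Probab.* 28, no. 20.

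Bass, R. F., Eisenbaum, N. and Shi, Z. (2000). The most visited sites of symmetric stable processes. *Probab. Theory Related Fields* 116, 391–404.

Bass, R. F. and Griffin, P. S. (1985). The most visited site of Brownian motion and simple random walk. *Z. Wahrsch. Verw. Gebiete* 70, 417–436.

Bentkus, V. (2003). On the dependence of the Berry–Esseen bound on dimension. *J. Statist. Plann. Inference* 113, 385–402.

Cheliotis, D. (2008). Localization of favorite points for diffusion in a random environment. *Stochastic Process. Appl.* 118, 1159–1189.

Dembo, A., Peres, Y., Rosen, J. and Zeitouni, O. (2001). Thick points for planar Brownian motion and the Erdős–Taylor conjecture on random walk. *Acta Math.* 186, 239–270.

Eisenbaum, N. and Khoshnevisan, D. (2002). On the most visited sites of symmetric Markov processes. *Stochastic Process. Appl.* 101, 241–256.

Erdős, P. and Révész, P. (1984). On the favourite points of a random walk. *Mathematical Structures–Computational Mathematics–Mathematical Modelling* 2, 152–157.

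Hu, Y. and Shi, Z. (2000). The problem of the most visited site in random environment. *Probab. Theory Related Fields* 116, 273–302.

Hu, Y. and Shi, Z. (2015). The most visited sites of biased random walks on trees. *Electron. J. Probab.* 20. arXiv:1502.02831.

Lawler, G. F. and Limic, V. (2010). *Random Walk: A Modern Introduction*. Cambridge University Press.

Lifshits, M. A. and Shi, Z. (2004). The escape rate of favorite sites of simple random walk and Brownian motion. *Ann. Probab.* 32, 129–152.

Lyons, R. and Peres, Y. (2016). *Probability on Trees and Networks*. Cambridge University Press.

Marcus, M. B. (2001). The most visited sites of certain Lévy processes. *J. Theoret. Probab.* 14, 867–885.

Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* 12, 211–227.

Petrov, V. V. (1995). *Limit Theorems of Probability Theory*. Oxford University Press.

Spitzer, F. (1956). A combinatorial lemma and its application to probability theory. *Trans. Amer. Math. Soc.* 82, 323–339.

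Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. Inst. Hautes Études Sci.* 81, 73–205.
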